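\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\T}{\mathcal T(S)}
\newcommand{\Q}{\mathcal Q^1(S)}
\newcommand{\hQ}{\hat{\mathcal Q}(S)}
\newcommand{\C}{\mathcal C(S)}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\FML}{\mathcal{FML}}
\newcommand{\U}{\mathcal U}
\newcommand{\R}{\mathbb R}

\begin{document}
\title{Topology of compact invariant sets for the Teichm\"uller flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an oriented surface of genus $g$ with $m$ punctures put $n=3g-4+m$, and suppose that $n\geq 1$. We show that the Teichm\"uller flow has a compact invariant set of topological dimension at least $2n+1$ into which every map from a compact $n$-dimensional polyhedron can be deformed. We also show that the space of cobounded laminations and the space of uniquely ergodic filling laminations are $(n-1)$-connected and linearly locally $(n-1)$-connected. The degree of connectivity is optimal in every genus, for these spaces and for the boundary of the curve graph.
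\end{abstract}

\maketitle

\section{Introduction}

Throughout, $S$ is a connected oriented surface of genus $g$ with $m$ punctures. We put
\[n=3g-4+m\]
and require $n\geq 1$. The \emph{Teichm\"uller space} $\T$ then has dimension $2n+2$. The holomorphic quadratic differentials of area one form a bundle $P:\Q\to\T$ with fibre $S^{2n+1}$, and this bundle carries the \emph{Teichm\"uller flow} $\Phi^t$.

Fix a torsion free subgroup $\Gamma$ of finite index in the mapping class group, and write $\hQ=\Q/\Gamma$. For $\epsilon>0$ let $K_\epsilon\subset\hQ$ be the union of all orbits along which the hyperbolic systole is at least $\epsilon$. This set is compact and invariant, and every compact invariant set lies in some $K_\epsilon$.

In two respects these sets are as large as they can be. Kleinbock and Weiss \cite{KW04} proved that the bounded orbits have full Hausdorff dimension. Hamenst\"adt \cite{H10b} proved that the topological entropy of $K_\epsilon$ tends to $6g-6+2m$, the entropy of the Lebesgue measure, as $\epsilon\to0$.

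Neither result says much about the topology of $K_\epsilon$, since suspensions of Cantor sets can have both properties. There is also a real obstacle. The vertical lamination of a bounded orbit has to cross every simple closed curve, and the laminations which miss some curve form a dense union of hypersurfaces. We determine the exact range of dimensions in which this obstacle can be overcome.

\begin{theo}\label{thm1}
The following holds for all sufficiently small $\epsilon>0$.
\begin{enumerate}
\item Every continuous map from a compact polyhedron of dimension at most $n$ into $\hQ$ is homotopic to a map into $K_\epsilon$.
\item The topological dimension of $K_\epsilon$ is at least $2n+1=6g-7+2m$.
\item There is a map from the torus of dimension $n+1$ into $\hQ$ which is not homotopic to a map into any compact invariant set.
\end{enumerate}
\end{theo}

In particular, a single compact invariant set carries the fundamental group $\Gamma$ and all homology of $\hQ$ up to degree $3g-4+m$.

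The second result concerns the endpoints of bounded orbits. By a theorem of Klarreich \cite{Kl99}, the Gromov boundary $\partial\C$ of the \emph{curve graph} $\C$ is the space of minimal geodesic laminations which fill $S$. Such a lamination is \emph{cobounded} if it supports the vertical measured lamination of a differential whose forward orbit in $\hQ$ is relatively compact. Cobounded laminations are uniquely ergodic \cite{M92}.

Leininger and Schleimer \cite{LS09} showed that $\partial\C$ is connected for most $S$. Gabai \cite{G09,G14} showed that it is always $(n-1)$-connected and locally $(n-1)$-connected. Finer statements have been obtained for paths. Chaika and Hensel \cite{CH} proved that the cobounded laminations and the uniquely ergodic laminations form path connected and locally path connected sets if $g\geq5$, or if $g\geq2$ and $m\geq1$. Wright \cite{W} proved that $\partial\C$ is linearly connected. For suitable surfaces, spheres of cobounded laminations were constructed in \cite{LS14}.

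The next theorem extends the results of \cite{CH} and \cite{W} to all surfaces with $n\geq1$ and to the whole range of dimensions in Gabai's theorem. Diameters are taken in the visual metric on $\partial\C$ based at an arbitrary curve.

\begin{theo}\label{thm2}
There is a number $C>0$ with the following property. For $1\leq k\leq n$, every nonconstant continuous map $f:S^{k-1}\to\partial\C$ has a continuous extension $\bar f:D^k\to\partial\C$ which maps the interior of the ball to cobounded laminations and satisfies
\[{\rm diam}\,\bar f(D^k)\leq C\,{\rm diam}\,f(S^{k-1}).\]
Hence every subset of $\partial\C$ containing the cobounded laminations is $(n-1)$-connected and locally $(n-1)$-connected.
\end{theo}

This applies to the cobounded laminations and to the uniquely ergodic filling laminations. On these two sets the topology of $\partial\C$ agrees with that of projective measured lamination space.

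For punctured spheres, $\partial\C$ is the N\"obeling space of dimension $n$ \cite{G14}, so it is not $n$-connected. In higher genus one might expect more. The curve complex of a closed surface is homotopy equivalent to a wedge of spheres of dimension $2g-2$ \cite{Ha86}, which is less than $n$ for $g\geq3$, and Alexander duality suggests a corresponding gain in connectivity at infinity (compare the conjectures at the end of \cite{G14}). This gain does not occur.

\begin{theo}\label{thm3}
If $X\subset\partial\C$ contains the cobounded laminations, then $\pi_n(X)\neq0$. In particular $\pi_n(\partial\C)\neq0$ for all $g$ and $m$ with $n\geq1$.
\end{theo}

Section 2 collects what we need about laminations and the curve graph. In Section 3 we push $n$-dimensional families of measured laminations off closed sets of laminations which do not fill. Two ideas used there are due to Gabai \cite{G14}: one escapes from the laminations disjoint from a curve by lowering the weight of that curve, and one controls limits by open conditions on leaves. We organize the argument differently, by means of a Baire property, and we do not use Gabai's theorem. In Section 4 this qualitative statement is turned into a step with uniform constants which can be iterated. The stability theorem of \cite{H10a} then produces bounded orbits, and we obtain Theorem \ref{thm2} and the first part of Theorem \ref{thm1}. The remaining assertions are proved in Section 5 with the help of a reflection of $S$.

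\section{Laminations and the curve graph}

A constant is called \emph{universal} if it depends only on $S$ and $\Gamma$. We write $O(1)$ for a quantity bounded in absolute value by a universal constant.

Fix a complete hyperbolic metric of finite area on $S$. A \emph{curve} is a simple closed geodesic. Geodesic laminations are compact, and we regard them as subsets of the bundle $PTS$ of tangent lines. We use the following standard facts \cite{CB88,PH92}.

Geodesic laminations form a compact space in the Hausdorff topology. A lamination has finitely many minimal components, and the limit set of each half-leaf is one of them. A minimal lamination is either a curve or \emph{arational}. The supports of measured laminations are precisely the finite disjoint unions of minimal laminations.

We write $\ML$ for the space of measured laminations, $\PML$ for its projectivization, and $\iota$ for the intersection form. Two measured laminations have positive intersection number if and only if their supports \emph{cross}, that is, meet transversely. If $\xi_i\to\xi$ in $\PML$, then each line in the support of $\xi$ is a limit of lines in the supports of the $\xi_i$.

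An arational minimal lamination $\eta$ fills a unique subsurface with geodesic boundary. We say that the boundary curves $c$ of this subsurface \emph{border} $\eta$. On at least one side of $c$, the region between $c$ and $\eta$ is a \emph{crown}, an annulus bounded by $c$ and finitely many leaves of $\eta$. A geodesic which enters the crown through $c$ either crosses $\eta$ or is asymptotic to it. Therefore
\begin{equation}\label{border}
\text{if $c$ borders $\eta$, then a minimal lamination crossing $c$ crosses $\eta$.}
\end{equation}

Let $\FML\subset\PML$ be the dense set of points whose support is minimal and fills $S$. These are the points which cross every curve. If $\xi\in\FML$ and $\iota(\xi,\eta)=0$, then $\xi$ and $\eta$ have the same support.

A pants decomposition $c_0,\dots,c_n$ defines \emph{Dehn--Thurston coordinates} $(a_j,t_j)_{0\leq j\leq n}$ on $\ML$ \cite{PH92}. Here $a_j=\iota(\cdot,c_j)$, and $(a_j,t_j)$ ranges over $[0,\infty)\times\R$ with $(0,t)$ identified with $(0,-t)$. If $a_j=0$, then $|t_j|$ is the weight of $c_j$, and this weight does not affect the other coordinates. A Dehn twist $T_j$ about $c_j$ adds $a_j$ to $t_j$ and fixes all other coordinates. We obtain a homogeneous homeomorphism
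\begin{equation}\label{DT}
\ML\cong\mathbb C^{n+1}
\end{equation}
under which $a_j=0$ means that the $j$-th coordinate lies in $[0,\infty)$. In that case the coordinate equals the weight of $c_j$.

A differential $q\in\Q$ has a vertical and a horizontal measured lamination $q_v,q_h$, with projective classes $q^+,q^-$. The flow multiplies them by $e^t$ and $e^{-t}$. The map $q\mapsto(q_v,q_h)$ is a homeomorphism onto the set of pairs with intersection number one such that every nonzero measured lamination crosses one of the two \cite{GM91}.

The map $q\mapsto(Pq,q^+)$ is a homeomorphism onto $\T\times\PML$ \cite{HM79}. If $q$ corresponds to $(x,\xi)$, we write $\xi_x=q_v$ and $r_{x,\xi}(t)=P\Phi^tq$. We also put
\[\iota_x(\xi,\eta)=\iota(\xi_x,\eta_x).\]
The \emph{backward ray} of $q$ is the ray $t\mapsto P\Phi^{-t}q=r_{Pq,q^-}(t)$, $t\geq0$.

Let $d_T$ be the Teichm\"uller distance and $d$ the distance in $\C$. Choose a $\Gamma$-equivariant map $\Upsilon:\T\to\C$ which assigns to each surface a curve of universally bounded length. We apply $d$, the Gromov product $(\cdot|\cdot)_o$ and the notion of convergence to $\partial\C$ to points of $\T$ by way of $\Upsilon$.

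\begin{theorem}[\cite{MM99,Kl99}]\label{MM}\leavevmode
\begin{enumerate}
\item The graph $\C$ is hyperbolic. The map $\Upsilon$ is coarsely Lipschitz, and it sends Teichm\"uller geodesics to unparametrized quasi-geodesics with universal constants.
\item For each $\ell>0$ there is $\kappa(\ell)$ such that $d(c,Pq)\leq\kappa(\ell)$ whenever $q\in\Q$ and $c$ is a curve with $\iota(c,q_v)+\iota(c,q_h)\leq\ell$.
\item Forgetting the measure defines a continuous surjection $F:\FML\to\partial\C$. If $\xi\in\FML$, then $r_{x,\xi}(t)\to F\xi$ as $t\to\infty$. A bounded set of curves has no accumulation point in $\FML$.
\end{enumerate}
\end{theorem}

The second part comes from the annulus lemma \cite[Lemma 5.1]{MM99}. The flat metric of $q$ contains an essential annulus of universal width. Its core has bounded extremal length, and its intersection number with $c$ is at most a universal multiple of $\ell$.

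By the first part there is a universal $\delta$ such that
\begin{equation}\label{hyp}
(a|c)_o\geq\min\{(a|b)_o,(b|c)_o\}-\delta
\end{equation}
for all $a,b,c\in\C\cup\partial\C$. If $y$ lies on the Teichm\"uller geodesic from $x$ to $z$, then $(x|z)_y=O(1)$. By the triangle inequality this gives, for every $o$,
\begin{equation}\label{geod}
d(x,y)\leq d(x,z)+O(1),\qquad (x|y)_o\geq(x|z)_o-O(1).
\end{equation}
The visual metric based at a curve $c$ is comparable to $e^{-\beta(\cdot|\cdot)_c}$, where $\beta>0$ and the constants of comparison are universal \cite{BH99}.

Our source of bounded orbits is the following theorem.

\begin{theorem}[\cite{H10a,M92}]\label{stable}
For each $p>1$ there is $\epsilon>0$ with the following property. Suppose that $\gamma:\R\to\T$ and $\Upsilon\circ\gamma$ are both $p$-quasi-geodesics. Then $\gamma$ is at finite Hausdorff distance from the projection of an orbit of $\Phi^t$ which lies over $K_\epsilon$. The vertical and horizontal laminations of this orbit are uniquely ergodic, and their supports are the two endpoints of $\Upsilon\circ\gamma$ in $\partial\C$.
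\end{theorem}

We derive three lemmas from these facts.

\begin{lemma}\label{angle}\leavevmode
\begin{enumerate}
\item For each $\alpha>0$ there is $\chi(\alpha)$ such that $\iota_x(\xi,\eta)>\alpha$ implies
\[(r_{x,\xi}(s)\,|\,r_{x,\eta}(t))_x\leq\chi(\alpha)\quad\text{for all }s,t\geq0.\]
\item If $r_{x,\xi_i}(t_i)\to\lambda\in\partial\C$ with $t_i\geq0$, then every accumulation point of the $\xi_i$ has support $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $s,t$ and let $p$ be the Gromov product in (1). A small perturbation of $\xi$ and $\eta$ changes $p$ by $O(1)$, so we may assume that $\xi,\eta\in\FML$. There is then a differential $q$ with $q_v=\xi_x/b$ and $q_h=\eta_x/b$, where $b^2=\iota_x(\xi,\eta)$.

The curve $\Upsilon(x)$ has bounded extremal length on $x$, and hence bounded intersection number with $\xi_x$ and $\eta_x$. By Theorem \ref{MM}(2), $d(x,Pq)$ is bounded in terms of $\alpha$. The geodesic of $q$ joins $F\eta$ to $F\xi$, so $(F\xi|F\eta)_x$ is bounded in terms of $\alpha$ as well. On the other hand, (\ref{geod}) gives
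\[(r_{x,\xi}(s)|F\xi)_x\geq d(x,r_{x,\xi}(s))-O(1)\geq p-O(1),\]
and likewise for $\eta$. Two applications of (\ref{hyp}) yield $p\leq(F\xi|F\eta)_x+O(1)$. This proves (1).

For (2) let $\eta$ have support $\lambda$. Then $(r_{x,\xi_i}(t_i)|r_{x,\eta}(i))_x\to\infty$, so $\iota_x(\xi_i,\eta)\to0$ by (1).
\end{proof}

The second part shows that $F$ restricts to a homeomorphism between the uniquely ergodic points of $\FML$ and their image. We identify these two sets from now on.

The next lemma is a weak form of the retraction onto the thick part constructed in \cite{JW10}.

\begin{lemma}\label{retract}
There are $\epsilon_0>0$ and a continuous $\Gamma$-equivariant map $\rho:\T\to\T$ such that, for all $x$, the systole of $\rho(x)$ is at least $\epsilon_0$ and $d(x,\rho(x))=O(1)$.
\end{lemma}
\begin{proof}
Choose $\epsilon_0$ so that closed geodesics of length at most $3\epsilon_0$ are simple and disjoint. Fenchel--Nielsen coordinates and a partition of unity on $\T/\Gamma$ provide an invariant vector field along which every length not exceeding $2\epsilon_0$ has derivative one.

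Along its flow, the minimum of the systole and $2\epsilon_0$ grows with unit speed until it reaches $2\epsilon_0$, and it is constant afterwards. So the forward flow is complete by Mumford's compactness theorem. Let $\rho(x)$ be the image of $x$ at time $\max\{0,\epsilon_0-{\rm sys}(x)\}$. If $\rho(x)\neq x$, then a shortest curve on $x$ has length $\epsilon_0$ on $\rho(x)$.
\end{proof}

\begin{lemma}\label{fill}
Let $o\in\T$ and let $Z$ be a simplicial complex of dimension at most $n+1$. Every map $y$ from the vertices of $Z$ to $\T$ extends continuously to $Z$ in such a way that
\[(y(w)|y(w'))_o\geq\min_{v,v'}\,(y(v)|y(v'))_o-O(1)\]
for any two points $w,w'$ of a simplex. The minimum is over the vertices of that simplex.
\end{lemma}
\begin{proof}
Proceed by induction over the skeleta. Write a simplex as the cone over its boundary, send the cone point to the image of one of the vertices, and send the cone lines to Teichm\"uller geodesics. By (\ref{hyp}) and (\ref{geod}), each dimension costs $O(1)$.
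\end{proof}

\section{Laminations which do not fill can be avoided}

For a closed set $X\subset\PML$ put
\[R(X)=\{\xi\in\PML\mid\iota(\xi,\eta)=0\text{ for some }\eta\in X\}.\]
This set is closed and contains $X$. If $X$ is disjoint from $\FML$, then so is $R(X)$. For a multicurve $\sigma$ let $Z_\sigma$ be the set of points which cross no component of $\sigma$, with $Z_\emptyset=\PML$.

In this section we prove

\begin{theorem}\label{avoid}
Let $X,Y\subset\PML$ be closed, with $Y\cap\FML=\emptyset$. Let $D$ be a closed ball of dimension at most $n$, and let $f:D\to\PML-R(X)$ be a continuous map with $f(\partial D)\cap R(Y)=\emptyset$. Then $f$ is homotopic in $\PML-R(X)$, relative to $\partial D$, to a map whose image misses $R(Y)$.
\end{theorem}

We shall remove $R(Y)$ piece by piece. To find the pieces we use a coarser topology on $\PML$. It ignores transverse measures, and it ignores closed leaves which border other components.

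For minimal laminations write $\eta_i\to\eta$ if some line in $\eta$ is a limit of lines in the $\eta_i$. Since the leaves of $\eta$ are dense, this then holds for every line in $\eta$.

\begin{definition}
A set $\U$ of minimal laminations is \emph{admissible} if it has the following two properties.
\begin{enumerate}
\item[(A1)] If $\eta_i\to\eta\in\U$, then $\eta_i\in\U$ for large $i$.
\item[(A2)] If a curve $c\in\U$ borders $\eta$, then $\eta\in\U$.
\end{enumerate}
Let $\langle\U\rangle\subset\PML$ be the set of points whose support has a component in $\U$. The \emph{support topology} is the topology generated by the sets $\langle\U\rangle$ with $\U$ admissible. Its open and closed sets are called \emph{s-open} and \emph{s-closed}.
\end{definition}

Suppose that every line in the support of $\zeta$ is a limit of lines in the supports of a sequence $\zeta_i$. By (A1), $\zeta_i$ then converges to $\zeta$ in the support topology. In particular, s-closed sets are closed in the usual sense. Another consequence of (A1) is this:
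\begin{equation}\label{nbhd}
\parbox{0.82\textwidth}{if $\U$ is admissible and $v\in\eta\in\U$, then $v$ has a neighborhood $V$ in $PTS$ such that every minimal lamination meeting $\overline V$ belongs to $\U$.}
\end{equation}

\begin{lemma}\label{Rclosed}
For every closed set $X\subset\PML$, the set $R(X)$ is s-closed. In particular the sets $Z_\sigma$ are s-closed.
\end{lemma}
\begin{proof}
For a compact set $N\subset\PML$ let $\U_N$ consist of the minimal laminations which cross every point of $N$. Property (A2) follows from (\ref{border}). To check (A1), suppose that $\nu_i\to\nu\in\U_N$ and that $\nu_i$ does not cross $\eta_i\in N$. We may assume that $\eta_i\to\eta\in N$. A leaf of $\nu$ crosses a leaf of $\eta$, and these leaves are limits of leaves of $\nu_i$ and $\eta_i$. This is a contradiction.

Now let $\zeta\notin R(X)$. Each $\eta\in X$ is crossed by a component of $\zeta$, and this component crosses all points in a compact neighborhood of $\eta$. Cover $X$ by finitely many such neighborhoods $N_j$. Then $\bigcap_j\langle\U_{N_j}\rangle$ contains $\zeta$ and misses $R(X)$.
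\end{proof}

We also need small admissible sets. For an open set $V\subset PTS$, let $\mathcal S(V)$ consist of the arational minimal laminations which meet $V$, together with those curves $c$ meeting $V$ for which every lamination bordered by $c$ meets $V$.

\begin{lemma}\label{safe}
Suppose that the minimal lamination $\eta$ meets $V$, that $\eta_i\to\eta$, and that $\eta_i\neq\eta$ for all $i$. Then $\eta_i\in\mathcal S(V)$ for large $i$. Consequently $\mathcal S(V)$ is admissible.
\end{lemma}
\begin{proof}
For large $i$ the lamination $\eta_i$ meets $V$. If the claim fails, we may therefore assume that each $\eta_i$ is a curve bordering a lamination $\nu_i$ which misses $V$. No curve occurs infinitely often, because such a curve would be equal to $\eta$. So the lengths of the $\eta_i$ tend to infinity.

Choose an open set $V_0$ which meets $\eta$ and has compact closure in $V$. A leaf of $\eta$ spends infinite time in $V_0$, and the $\eta_i$ follow longer and longer segments of this leaf. Hence the length $\ell_i$ of $\eta_i\cap V_0$ tends to infinity.

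Disjoint geodesics which come close to each other are almost parallel. So there is $r>0$ such that, for all $i$, the lamination $\nu_i$ has distance greater than $r$ from the foot points of $\eta_i\cap V_0$. At these points erect the perpendiculars of length $r$ pointing into the crown between $\eta_i$ and $\nu_i$. They stay in the crown and are pairwise disjoint. Thus they cover an area of at least $r\ell_i$, which exceeds the area of $S$ for large $i$.

This proves the claim. Property (A1) for $\mathcal S(V)$ follows, and (A2) holds by definition.
\end{proof}

The support topology is not Hausdorff. Nevertheless the following holds.

\begin{lemma}\label{baire}
Every s-closed set $A$ is a Baire space in the support topology.
\end{lemma}
\begin{proof}
Call the sets $A\cap\langle\U_1\rangle\cap\dots\cap\langle\U_r\rangle$ with admissible $\U_j$ \emph{basic}. We begin with a dichotomy. Let $\U$ be admissible and let $B\subset\langle\U\rangle$ be basic and nonempty. We claim that one of the following holds.
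\begin{enumerate}
\item[(a)] There are a curve $c\in\U$ and a nonempty basic subset of $B$ all of whose points have $c$ as a leaf.
\item[(b)] There is $\eta\in\U$ such that $B\cap\langle\mathcal S(V)\rangle\neq\emptyset$ for every open set $V$ meeting $\eta$.
\end{enumerate}

Let $\mathcal K\neq\emptyset$ be the set of elements of $\U$ which occur as components of points of $B$. If $\mathcal K$ contains an arational lamination, then (b) holds. If some $\eta\in\U$ is a limit of elements of $\mathcal K-\{\eta\}$, then (b) holds by Lemma \ref{safe}.

In the remaining case choose $c\in\mathcal K$ and put $\U'=(\U-\mathcal K)\cup\{c\}$. We have removed from $\U$ only curves, and they do not accumulate in $\U'$. So $\U'$ is admissible, and $B\cap\langle\U'\rangle$ is as in (a). This proves the claim.

Now let $U\subset A$ be nonempty and relatively s-open, and let $G_1,G_2,\dots$ be dense relatively s-open subsets of $A$. We construct nonempty basic sets $B_1\supset B_2\supset\cdots$ by interlacing steps of two kinds.

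The $k$-th step of the first kind passes to a nonempty basic subset of $U\cap G_k$. It puts the finitely many admissible sets which describe this subset on a list.

A step of the second kind treats one set $\U$ on the list. Each set on the list is treated again and again, unless it has been \emph{settled}.

In the first treatment we apply the dichotomy to $\U$ and the current basic set. In case (a) we pass to the subset given there, and $\U$ is settled. In case (b) we use (\ref{nbhd}) to choose a relatively compact open set $V_1$ meeting $\eta$ such that all minimal laminations meeting $\overline{V_1}$ belong to $\U$. We then intersect the current basic set with $\langle\mathcal S(V_1)\rangle$.

In treatment number $j+1$ we apply the dichotomy to $\mathcal S(V_j)\subset\U$. In case (a) we again pass to the subset given there, and $\U$ is settled. In case (b) the lamination $\eta$ contains a line in $V_j\subset V_1$, and the leaf through this line spends infinite time in $V_1$. Choose a neighborhood $V_{j+1}$ of the line such that $\overline{V_{j+1}}\subset V_j$ and such that every geodesic meeting $\overline{V_{j+1}}$ spends time greater than $j$ in $V_1$. Then intersect with $\langle\mathcal S(V_{j+1})\rangle$.

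Pick $\zeta_i\in B_i$. Along a subsequence the supports converge in the Hausdorff topology to a lamination $\lambda$. Let $\zeta$ be a measured lamination whose support is the union of the minimal components of $\lambda$. The subsequence converges to $\zeta$ in the support topology, so $\zeta\in A$.

We claim that $\zeta\in\langle\U\rangle$ for every $\U$ on the list. If $\U$ was settled, then $\lambda$ contains a curve belonging to $\U$. Otherwise $\lambda$ meets every $\overline{V_j}$, and hence it contains a line in their intersection. The leaf through this line spends infinite time in $V_1$. Thus a minimal component of $\lambda$ meets $\overline{V_1}$, and this component belongs to $\U$. It follows that $\zeta\in U\cap\bigcap_kG_k$.
\end{proof}

We can now find the pieces.

\begin{lemma}\label{piece}
Let $A$ be s-closed, and let $W\subset A$ be nonempty, relatively s-open and disjoint from $\FML$. Then $W$ contains a nonempty relatively s-open set $O$ of one of the following types.
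\begin{enumerate}
\item $O\subset Z_\sigma$ for a pants decomposition $\sigma$.
\item There is a curve $c$ such that $O\subset Z_c$, such that $c\notin O$, and such that $O$ is invariant under replacing the weight of $c$ by any number in $[0,\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
All topological notions in this proof refer to the support topology on $A$. Let $\sigma$ be a multicurve, possibly empty, with the largest number of components such that $Z_\sigma$ contains a nonempty open subset $B$ of $W$. If $\sigma$ is a pants decomposition, take $O=B$. Assume that it is not.

For every curve $a$ in $S-\sigma$, the closed set $Z_a$ has empty interior in $B$, by the maximality of $\sigma$. By Lemma \ref{baire}, the set $B_*$ of points of $B$ which cross all these curves is dense in $B$. Since $W$ misses $\FML$, the multicurve $\sigma$ is not empty.

Choose a component $S_0$ of $S-\sigma$ which is not a pair of pants, and a curve $c\in\sigma$ in its boundary. Each point of $B_*$ has an arational component which fills $S_0$, and this component is bordered by $c$. By (A2),
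\begin{equation}\label{generic}
B_*\subset\langle\U-\{c\}\rangle\quad\text{for every admissible $\U$ containing $c$.}
\end{equation}

We claim that $\zeta+sc\in A$ for all $\zeta\in B$ and $s>0$. Otherwise $\zeta+sc$ lies in a set $\bigcap_j\langle\U_j\rangle$ disjoint from $A$. The sets $\langle\U_j\rangle$ with $c\notin\U_j$ contain $\zeta$, so their intersection contains a point of $B_*$. By (\ref{generic}) this point also lies in the other sets $\langle\U_j\rangle$. This contradicts $B_*\subset A$.

Choose a nonempty basic set $A\cap\langle\U_1\rangle\cap\dots\cap\langle\U_r\rangle\subset B$ with $r\geq1$. It meets $B_*$. The sets $\U_j-\{c\}$ are admissible, and by (\ref{generic}) the set
\[O=A\cap\langle\U_1-\{c\}\rangle\cap\dots\cap\langle\U_r-\{c\}\rangle\]
is still nonempty. It does not contain $c$.

Changing the weight of $c$ in a point of $O$ does not affect membership in the sets $\langle\U_j-\{c\}\rangle$. For a positive weight the new point lies in $A$, by the claim and because membership in $A$ depends only on the support. For weight zero it lies in $A$ because $A$ is closed in the usual sense.
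\end{proof}

\begin{proof}[Proof of Theorem \ref{avoid}]
Consider all maps which are homotopic to $f$ in $\PML-R(X)$ relative to $\partial D$. Let $\mathcal A$ be the family of s-closed sets $A$ with $R(X)\subset A\subset R(X)\cup R(Y)$ which meet the image of each of these maps.

Suppose that the theorem fails. By Lemma \ref{Rclosed} we then have $R(X)\cup R(Y)\in\mathcal A$. The images of our maps are compact, so $\mathcal A$ contains the intersection of each of its chains. By Zorn's lemma it has a minimal element $A$.

Since $f$ misses $R(X)$, the set $W=A-R(X)$ is nonempty. It is disjoint from $\FML$. Let $O\subset W$ be as in Lemma \ref{piece}, and put $A'=A-O$. By minimality we may assume that $f$ misses $A'$. The set $E=f^{-1}(A)=f^{-1}(O)$ is compact and disjoint from $\partial D$. We obtain a contradiction by deforming $f$ off $O$ in the complement of $A'$.

Lift $f$ to $\ML-\{0\}$, and identify subsets of $\PML$ with the cones over them. Suppose that $O$ is of the first type. In the coordinates (\ref{DT}) for $\sigma$, it lies in the real subspace $\R^{n+1}\subset\mathbb C^{n+1}$, whose codimension exceeds the dimension of $D$. By general position, an arbitrarily small perturbation of $f$ relative to $\partial D$ misses this subspace on a fixed neighborhood of $E$. If the perturbation is small enough, then it stays off $A'$ everywhere and off $A$ outside this neighborhood.

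Suppose that $O$ is of the second type. Use the coordinates (\ref{DT}) with $c_0=c$, and write $f=(f_1,f_2):D\to\mathbb C\times\mathbb C^n$. Then $O=[0,\infty)\times O'$ for a set $O'\subset\mathbb C^n-\{0\}$.

The segments $[0,f_1(w)]\times\{f_2(w)\}$ with $w\in E$ form a compact subset of $O$, and hence of the open set $\ML-(A'\cup\{0\})$. So there are $r>0$ and a neighborhood $N$ of $E$, disjoint from $\partial D$, with the following property. On $N$ we have ${\rm Re}f_1>-r$, and the points
\[(f_1(w)-t,f_2(w)),\qquad w\in N,\quad 0\leq t\leq{\rm Re}f_1(w)+r,\]
lie in this open set. Let $\phi:D\to[0,1]$ be continuous, supported in $N$ and equal to one on $E$. Put
\[f^s=\bigl(f_1-s\phi\cdot({\rm Re}f_1+r),\,f_2\bigr),\qquad 0\leq s\leq1.\]
This homotopy misses $A'$ and $0$. For $w\in E$ the first coordinate of $f^1(w)$ is $-r$, so $f^1(w)\notin O$. The set $O$ is invariant under adding positive real numbers to the first coordinate, so for $w\notin E$ we have $f^1(w)\notin O$ as well. Thus $f^1$ misses $A$.
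\end{proof}

\section{Continuous families of bounded orbits}

Theorem \ref{avoid} gives no bound on the geometry of the laminations it produces. In this section we use it to make one step of prescribed length in the curve graph, at an angle to the incoming direction which is bounded from below independently of that length. Iterating this step produces bounded orbits.

The space $\hQ$ is a sphere bundle over a smooth manifold, and it can be triangulated. Fix a compact subpolyhedron $Q_0\subset\hQ$ which contains all differentials on surfaces with systole at least $\epsilon_0$, where $\epsilon_0$ is as in Lemma \ref{retract}. Let $\tilde Q_0\subset\Q$ be its preimage.

Let $G<\Gamma$ be a subgroup, possibly trivial. A \emph{$G$-complex} is a covering with deck group $G$, not necessarily connected, of a locally finite simplicial complex of dimension at most $n$. All maps defined on a $G$-complex are understood to be continuous and $G$-equivariant.

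\begin{lemma}\label{step}
There is a universal $\alpha>0$, and for each $L>0$ there is $T>0$, with the following property. For every map $u$ from a $G$-complex $Z$ to $\tilde Q_0$ there is a map $\xi:Z\to\PML$ such that, for all $z\in Z$ and $x=Pu(z)$,
\[\iota_x(\xi(z),u(z)^-)>\alpha\qquad\text{and}\qquad d(x,r_{x,\xi(z)}(T))\geq L.\]
\end{lemma}
\begin{proof}
The function $\iota_{Pq}(\eta,q^+)+\iota_{Pq}(\eta,q^-)$ on $\tilde Q_0\times\PML$ is continuous, positive and $\Gamma$-invariant. Let $2\alpha$ be its minimum. Triangulate $Q_0$ so finely that the lifted triangulation satisfies
\begin{equation}\label{fine}
\iota_{Pq'}(\eta,q^+)+\iota_{Pq'}(\eta,q'^-)>\alpha\quad\text{for all }\eta\in\PML
\end{equation}
whenever $q,q'$ lie in a common simplex.

For a simplex $\Delta$ of $\tilde Q_0$ let ${\rm St}(\Delta)$ be the union of the closed simplices containing it. Define a closed set
\[X_\Delta=\{\eta\mid\iota_{Pq'}(\eta,q'^-)\leq\alpha\text{ for some }q'\in{\rm St}(\Delta)\}.\]
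By (\ref{fine}) we have $q^+\notin R(X_\Delta)$ for all $q\in\Delta$.

Let $L'$ be a number to be specified below. Let $Y_\Delta$ be the closure in $\PML$ of the set of curves within distance $L'$ of $\Upsilon(P\,{\rm St}(\Delta))$. By Theorem \ref{MM}(3) it is disjoint from $\FML$. If $\Delta'$ is a face of $\Delta$, then $X_{\Delta'}\supset X_\Delta$ and $Y_{\Delta'}\supset Y_\Delta$.

We construct a continuous $\Gamma$-equivariant map $s$ from the $n$-skeleton of $\tilde Q_0$ to $\PML$ such that
\begin{equation}\label{section}
s(\Delta)\cap\bigl(R(X_\Delta)\cup R(Y_\Delta)\bigr)=\emptyset\quad\text{for all simplices }\Delta.
\end{equation}
Start with $q\mapsto q^+$. Assume inductively that every simplex $\Delta$ is mapped into the complement of $R(X_\Delta)$, and that (\ref{section}) holds for the simplices of dimension less than $k$.

The boundary of a $k$-simplex $\Delta$ is mapped off $R(Y_\Delta)$. By Theorem \ref{avoid} we can deform the map on $\Delta$, relative to the boundary and in the complement of $R(X_\Delta)$, until (\ref{section}) holds. Do this for one $k$-simplex in each $\Gamma$-orbit. Then extend the homotopy equivariantly over the higher simplices $\Delta''$, one dimension at a time, within the complement of $R(X_{\Delta''})$. This is possible by the homotopy extension property and the inclusions above. The induction is complete.

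Let $E$ be the set of pairs $(q',s(q))$ where $q$ is in the $n$-skeleton and $q'$ lies in a common simplex with $q$. It is compact modulo $\Gamma$. Let $(q',\eta)\in E$ and $x=Pq'$. By (\ref{section}), $\iota_x(\eta,q'^-)>\alpha$.

We claim that the ray $r_{x,\eta}$ reaches distance at least $L'-\kappa(1)$ from $x$ in $\C$. If $\eta\in\FML$, then the ray is unbounded in $\C$. Otherwise there is a curve $c$ with $\iota(c,\eta)=0$, and $d(c,x)>L'$ by (\ref{section}). Along the ray, $c$ does not cross the vertical lamination, and its intersection number with the horizontal lamination tends to zero. The claim follows from Theorem \ref{MM}(2).

By continuity of rays and (\ref{geod}), each point of $E$ has a neighborhood on which the distance is at least $L'-O(1)$ at all sufficiently large times. Choose $L'$ so that this bound is at least $L$. By compactness a single time $T$ works for all of $E$.

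Finally, apply simplicial approximation to the map $Z/G\to Q_0$ induced by $u$, and lift. This gives a map $u'$ from $Z$ to the $n$-skeleton of $\tilde Q_0$ such that $u(z)$ and $u'(z)$ always lie in a common simplex. Put $\xi=s\circ u'$.
\end{proof}

\begin{proposition}\label{family}
There are universal constants $a,b,\epsilon>0$ with the following property. For every map $u$ from a $G$-complex $Z$ to $\tilde Q_0$ there are maps $x_j:Z\to\T$, $j\in\mathbb Z$, with $x_0=Pu$, such that the following holds at each $z\in Z$.
\begin{enumerate}
\item We have $d_T(x_j,x_{j+1})\leq b$, $d(x_i,x_j)\geq j-i$ and $(x_i|x_k)_{x_j}\leq a$ for all $i\leq j\leq k$.
\item We have $(y|x_j)_{x_0}\leq a$ for all $j\geq0$ and all $y$ on the backward ray of $u(z)$.
\item The limits $\lambda^\pm(z)=\lim_{j\to\pm\infty}x_j(z)\in\partial\C$ are cobounded and depend continuously on $z$. They are the vertical and horizontal laminations of an orbit over $K_\epsilon$.
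\end{enumerate}
\end{proposition}
\begin{proof}
Let $a_1$ be a universal bound for $d(x,\rho(x))$, and put $a_0=\chi(\alpha)+a_1$. Apply Lemma \ref{step} with $L=2a_0+4\delta+1+a_1$.

Put $u_0=u$. Given $u_j:Z\to\tilde Q_0$, put $x_j=Pu_j$, let $\xi_j$ be the map provided by Lemma \ref{step}, and define
\[x_{j+1}=\rho(r_{x_j,\xi_j}(T)).\]
Then $d(x_j,x_{j+1})\geq2a_0+4\delta+1$. Let $u_{j+1}$ be the differential at $x_{j+1}$ whose backward ray passes through $x_j$. It lies in $\tilde Q_0$ and depends continuously on $z$. This defines $x_j$ for $j\geq0$.

To define $x_{-1},x_{-2},\dots$, run the same procedure starting from the differential at $x_0$ whose backward ray passes through $x_1$.

The continuous invariant function $d_T(x,\rho(r_{x,\xi}(T)))$ is bounded on $P\tilde Q_0\times\PML$. This gives the constant $b$. By Lemma \ref{angle}, we have $(x_{j-1}|x_{j+1})_{x_j}\leq a_0$ for all $j$, and $(y|x_1)_{x_0}\leq a_0$ for $y$ as in (2).

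The remaining estimates are the usual local-to-global argument. We claim that $(x_i|x_{j+1})_{x_j}\leq a_0+\delta$ for $i<j$. This is known for $j=i+1$. If it holds for $j-1$, then
\[(x_i|x_{j-1})_{x_j}=d(x_{j-1},x_j)-(x_i|x_j)_{x_{j-1}}>a_0+3\delta,\]
and (\ref{hyp}) gives the claim for $j$. Hence $d(x_i,x_{j+1})\geq d(x_i,x_j)+1$.

By symmetry, $(x_{j+1}|x_k)_{x_j}>a_0+3\delta$ for $k>j$. One more application of (\ref{hyp}) gives (1) and (2) with $a=a_0+2\delta$.

By (1) the limits $\lambda^\pm(z)$ exist, and $(x_{\pm j}|\lambda^\pm)_{x_0}\geq j-O(1)$ for $j\geq0$. Each $x_j$ is continuous and $\Upsilon$ is coarsely Lipschitz, so $\lambda^\pm$ are continuous.

Join $x_j(z)$ to $x_{j+1}(z)$ by a Teichm\"uller geodesic parametrized on $[j,j+1]$. The resulting path is $b$-Lipschitz, and its image under $\Upsilon$ is a quasi-geodesic with universal constants. Since $\Upsilon$ is coarsely Lipschitz, the path itself is such a quasi-geodesic too. Now (3) follows from Theorem \ref{stable}.
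\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{thm1}]
Let $f:Y\to\hQ$ be a map from a compact polyhedron of dimension at most $n$. Pulling back the covering $\Q\to\hQ$ gives a $\Gamma$-complex $Z$ and a lift $\tilde f:Z\to\Q$. Let $u(z)$ be the differential at $\rho(P\tilde f(z))$ with $u(z)^+=\tilde f(z)^+$, and apply Proposition \ref{family}.

Let $q(z)$ be the differential with $q(z)^\pm=\lambda^\pm(z)$, normalized by $q(z)_v=\lambda^+(z)_{x_0(z)}$. The map $q$ is continuous and equivariant. It descends to a map $f':Y\to K_\epsilon$.

The maps $P\tilde f$ and $Pq$ are equivariantly homotopic along Teichm\"uller geodesics. So $f$ and $f'$ have homotopic projections to $\T/\Gamma$. The fibre $S^{2n+1}$ of this projection is $n$-connected, and therefore $f$ and $f'$ are homotopic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let the visual metric be based at the curve $c$. Choose $o\in\T$ on which $c$ is shorter than $\epsilon_0$. Then $d(o,c)=O(1)$, and $o$ is not in the image of $\rho$. Let $R<\infty$ be the infimum of $(f(z)|f(z'))_o$ over all $z,z'\in S^{k-1}$.

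Let $Z$ be the interior of $D^k$, with a locally finite triangulation in which the diameters of the simplices tend to zero at the boundary. For a vertex $v$ let $z(v)\in S^{k-1}$ be a nearest point. Choose $y(v)\in\T$ with
\[(y(v)|f(z(v)))_o\geq R+|v-z(v)|^{-1}.\]
Extend $y$ to $Z$ by Lemma \ref{fill}, and replace it by $\rho\circ y$. By (\ref{hyp}) and the continuity of $f$, for $w\in Z$ and $z\in S^{k-1}$ we have
\begin{equation}\label{ext}
(y(w)|f(z))_o\geq R-O(1),\qquad(y(w)|f(z))_o\to\infty\ \text{ as }w\to z.
\end{equation}

Let $u(w)\in\tilde Q_0$ be the differential at $y(w)$ whose backward ray passes through $o$. Apply Proposition \ref{family} with trivial $G$. Its second part gives $(o|\lambda^+(w))_{y(w)}=O(1)$. Hence
\[(y(w)|\lambda^+(w))_o\geq d(o,y(w))-O(1)\geq(y(w)|f(z))_o-O(1).\]
By (\ref{hyp}), both assertions in (\ref{ext}) remain true with $\lambda^+(w)$ in place of $y(w)$. The second says that $\lambda^+$ extends $f$ continuously. The first gives the bound on the diameter.
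\end{proof}

\section{Twist tori and a lower bound for the dimension}

It remains to prove Theorem \ref{thm3} and the last two parts of Theorem \ref{thm1}. All of them rest on an elementary observation about reflections.

Fix a pants decomposition $c_0,\dots,c_n$ with Dehn twists $T_0,\dots,T_n$. Let $\Omega\subset\PML$ be the open set of points which cross every $c_j$. It contains $\FML$. Denote the standard basis of $\R^{n+1}$ by $e_0,\dots,e_n$.

\begin{lemma}\label{theta}
There is a continuous map $\theta:\Omega\to\R^{n+1}$ which has no zero on $\FML$ and satisfies $\theta(T_j\xi)=\theta(\xi)+e_j$ for all $j$.
\end{lemma}
\begin{proof}
A hyperbolic pair of pants has a reflection whose fixed set consists of its three seams. Glue the pairs of pants so that the endpoints of the seams match. The resulting hyperbolic surface has an orientation reversing isometric involution $\tau$ with nonempty fixed set which preserves each $c_j$. We have $a_j(\tau\xi)=a_j(\xi)$ and $\tau T_j=T_j^{-1}\tau$. Put
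\[\theta_j(\xi)=\frac{t_j(\xi)-t_j(\tau\xi)}{2a_j(\xi)}.\]
This map is continuous and transforms as required. If $\theta(\xi)=0$, then $\xi$ and $\tau\xi$ have the same coordinates, so $\tau\xi=\xi$.

Suppose that in addition $\xi\in\FML$. A component of the fixed set of $\tau$ is a closed geodesic or a geodesic with both ends in cusps, so the support of $\xi$ crosses it. By minimality a leaf $\gamma$ crosses it at two different times $t_1,t_2$.

At a crossing, $\tau\gamma$ is a leaf through the same point. It therefore coincides with $\gamma$, and $\tau$ reverses its direction. Thus $\gamma(2t_1-t)=\tau\gamma(t)=\gamma(2t_2-t)$ for all $t$. So $\gamma$ is closed, which is impossible.
\end{proof}

Choose $N\geq1$ such that $T_j^N\in\Gamma$ for all $j$. These elements generate a group $G\cong\mathbb Z^{n+1}$. We let $T_j^N$ act on $\R^{n+1}$ as the translation by $Ne_j$.

Fenchel--Nielsen twisting along the $c_j$, followed by $\rho$, defines a $G$-equivariant map $\R^{n+1}\to\T$. Over each image point take the differential whose vertical lamination is a multiple of $c_0+\dots+c_n$. This gives a $G$-equivariant map
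\[u:\R^{n+1}\to\tilde Q_0.\]

\begin{proof}[Proof of the third part of Theorem \ref{thm1}]
Suppose that the map $\R^{n+1}/G\to\hQ$ induced by $u$ is homotopic to a map into a compact invariant set. Lift the homotopy and take vertical laminations. We obtain a continuous $G$-equivariant map $\xi:\R^{n+1}\to\FML$.

The map $w\mapsto\theta(\xi(w))-w$ is periodic and hence bounded. By Brouwer's fixed point theorem, $\theta\circ\xi$ has a zero. This contradicts Lemma \ref{theta}.
\end{proof}

Let $Z$ be the $n$-skeleton of the decomposition of $\R^{n+1}$ into cubes with vertex set $N\mathbb Z^{n+1}$. After a periodic subdivision it is a $G$-complex. Apply Proposition \ref{family} to $u|Z$. The map $w\mapsto\theta(\lambda^+(w))-w$ is bounded on $Z$, again by periodicity.

Let $D$ be a large cube centered at the origin whose boundary $\Sigma$ lies in $Z$, and put $f=\lambda^+|\Sigma$. If $D$ is large enough, then
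\begin{equation}\label{degree}
\theta\circ f:\Sigma\to\R^{n+1}-\{0\}\ \text{ is homotopic to the inclusion.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm3}]
The map $f$ takes values in the cobounded laminations. It therefore suffices to show that it has no continuous extension $\bar f:D\to\partial\C$.

Suppose that $\bar f$ exists, and fix $o\in\T$. Applying Lemma \ref{fill} to finer and finer triangulations of $D$, we find continuous maps $y_i:D\to\T-\{o\}$ with $(y_i(w)|\bar f(w))_o\geq i$ for all $w$. Let $\xi_i(w)\in\PML$ be the direction of the ray from $o$ through $y_i(w)$. It depends continuously on $w$.

If $w_i\to w$, then $y_i(w_i)\to\bar f(w)$. By Lemma \ref{angle}(2), every accumulation point of $\xi_i(w_i)$ has support $\bar f(w)$. Hence for large $i$ the image of $\xi_i$ lies in the neighborhood $\{\xi\in\Omega\mid\theta(\xi)\neq0\}$ of $\FML$.

Moreover, the values of $f$ are uniquely ergodic, so $\xi_i|\Sigma$ converges uniformly to $f$. It follows that $\theta\circ f$ is null homotopic in $\R^{n+1}-\{0\}$. This contradicts (\ref{degree}).
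\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{thm1}]
Put $\Lambda=f(\Sigma)$. By (\ref{degree}), the \v Cech cohomology group $\check H^n(\Lambda;\mathbb Q)$ is nonzero. If $M$ is a large multiple of $N$, then $\Lambda'=T_0^M\Lambda$ is disjoint from $\Lambda$, because their images under $\theta$ are disjoint. So the Gromov products of points of $\Lambda$ with points of $\Lambda'$, taken at a fixed base point, are bounded.

Let $\lambda=f(w)$ and $\lambda'=T_0^Mf(w')$. These points are the limits of the sequences $x_j(w)$ and $T_0^Mx_j(w')$, $j\geq0$, from Proposition \ref{family}. The initial points of these sequences lie in a fixed compact subset of $\T$.

Join the two sequences to a biinfinite piecewise geodesic path. By the first part of the proposition and the bound on Gromov products, this path and its image under $\Upsilon$ are quasi-geodesics, with constants independent of $w$ and $w'$. By Theorem \ref{stable} there is $\epsilon>0$ such that, for all $\lambda\in\Lambda$ and $\lambda'\in\Lambda'$, the orbit with vertical lamination $\lambda$ and horizontal lamination $\lambda'$ lies over $K_\epsilon$.

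Thus $\Lambda\times\Lambda'\times[0,1]$ embeds in the preimage of $K_\epsilon$ in $\Q$. By the K\"unneth formula,
\[\check H^{2n+1}\bigl(\Lambda\times\Lambda'\times[0,1],\,\Lambda\times\Lambda'\times\{0,1\};\mathbb Q\bigr)\neq0.\]
So this compact set has dimension at least $2n+1$. The projection $\Q\to\hQ$ is a local homeomorphism, and hence $\dim K_\epsilon\geq2n+1$.
\end{proof}

{\bf Remarks.}

1. For $g=0$ the space $\partial\C$ has dimension $n$ \cite{G14}. Locally, a compact invariant set embeds in $\partial\C\times\partial\C\times\R$. So in this case $\dim K_\epsilon=2n+1$ for small $\epsilon$. For general $g$ we have proved only the lower bound.

2. The spheres of cobounded laminations constructed above are essential, but we have not shown that they can be chosen embedded. They are not obtained as limit sets of subgroups, and the construction produces no new convex cocompact subgroups of the mapping class group.

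\end{document}
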